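\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\def\QED{\mbox{\rule[0pt]{1.5ex}{1.5ex}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\bv}{{\bf v}}
\newcommand{\be}{{\bf e}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bz}{{\bf z}}

\begin{document}
\title{On the Length of Linear Locally Decodable Codes\\ over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear locally decodable code maps $K$ source symbols to $N$ coded symbols over a field so that, after any $\delta N$ coded symbols are erased, each source symbol is still a linear combination of $q$ surviving ones. For binary codes it is known that $N \geq K^{q/(q-2)-o(1)}$, but the proofs deteriorate as the field grows. For three queries and an arbitrary field, the bound has stood at $N = \Omega(K^2)$. We prove that $N \geq K^{q/(q-2)-o(1)}$ for every fixed $q \geq 3$ and $\delta>0$, uniformly over all fields. In particular, three queries require nearly cubic length. The proof turns the code into a storage code over a graph and propagates the vanishing of polynomials along its edges.
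\end{abstract}

\allowdisplaybreaks
\section{Introduction}

Motivated by the need to read a small part of the data from a corrupted encoding, Katz and Trevisan \cite{KT} introduced locally decodable codes (LDCs). Here $K$ source symbols $W_1, \cdots, W_K$ are mapped to $N$ coded symbols $V_1, \cdots, V_N$, and each $W_k$ must be recoverable from $q$ coded symbols even if a constant fraction of them are corrupted. The quantity of interest is the smallest possible length $N$. We consider linear codes over a field $\F$ whose size is not restricted. This is the setting in which LDCs arise in polynomial identity testing \cite{DS} and matrix rigidity \cite{Dvir}.

With two queries the field plays no role, as the length is exponential in $K$ over every field \cite{GKST, DS}. With more queries, what is known depends on the field. For binary codes, $N \geq K^{q/(q-2)}$ up to logarithmic factors. This was proved for even $q$ in \cite{KdW}, for $q=3$ in \cite{AGKM}, and for all odd $q$ in \cite{BHKL, JM}. Extensions of these methods to larger alphabets lose factors that grow with the alphabet (see \cite{AGKM, AD} and the discussion in \cite{BGT}). For arbitrary fields, the strongest bounds that we know of are $N = \Omega(K^{q/(q-1)})$ \cite{KT} and Woodruff's $N = \Omega(K^2)$ for $q = 3$ \cite{Woodruff}. The quadratic bound was exceeded in \cite{DSW} for the more restrictive class of locally correctable codes over the reals. It has remained open whether the binary bounds hold over every field.

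\begin{table}[h]
\centering
\begin{tabular}{c|ccc}
Queries & Binary codes & Any field, earlier work & Any field, this work \\ \hline
$3$ & $3$ & $2$ & $3$ \\
$4$ & $2$ & $4/3$ & $2$ \\
$q \geq 5$ & $q/(q-2)$ & $q/(q-1)$ & $q/(q-2)$
\end{tabular}
\caption{\small Exponents $a$ in the lower bound $N \geq K^{a - o(1)}$.}
\label{tab}
\end{table}

Our proof resembles, and takes some terminology from, the converse argument of Li and Sun \cite{LS} for storage over graphs, where each node stores coded symbols and each edge decodes one source. At the highest rates, the two ends of an edge must carry the same information about the undesired sources. This alignment travels along paths, and a contradiction appears when an edge of another source is {\em internal}, i.e., joins two nodes of such a path. Li and Sun also identify the limit of the argument. When a node has room for different combinations on different edges, the aligned information drifts, and two such nodes on a path may replace it completely. The graphs that we obtain from an LDC over a large field have this defect at every node. We overcome it by propagating the vanishing of a polynomial, which passes from sufficiently many combinations at a node to all of them.

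In this work, we show that the binary exponents hold over every field (see Table \ref{tab}). The new exponent also exceeds $(q-1)/(q-2)$, the natural extrapolation of Woodruff's bound. The proof borrows from several places. The graph whose nodes are sets of coded symbols is a Kikuchi graph \cite{WAM}, used for LDCs in \cite{AGKM}. For odd $q$, the gluing of two decoding sets is from \cite{AGKM} and the separation of heavy tuples follows \cite{BHKL, JM}. Counting polynomials with vanishing derivatives is in the spirit of the method of multiplicities \cite{DKSS}, and one step uses a leading monomial argument as in \cite{Alon}. The new part is the converse in Theorem \ref{thm:system}, which replaces the spectral estimates of the binary proofs.

\section{Problem Statement and Definitions}\label{sec:model}

Let $\F$ be any field, finite or infinite. A linear code is given by vectors $\bv_1, \cdots, \bv_N \in \F^K$, and its coded symbols are $V_n = \sum_k \bv_n(k) W_k$. We write $\be_k$ for the $k$-th unit vector and $[K]$ for $\{1, \cdots, K\}$. The index $k$ of a source is also called a {\em color}.

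\begin{definition}[Linear LDC]\label{def:ldc}
The code is a $(q, \delta)$-LDC if for every $k \in [K]$ and every $Z \subset [N]$ with $|Z| \leq \delta N$, the vector $\be_k$ lies in the span of at most $q$ vectors $\bv_n$ with $n \notin Z$.
\end{definition}

Over a finite field this is implied by the usual definition, in which a randomized decoder reads $q$ symbols of a word with at most $\delta N$ errors and outputs $W_k$ with probability greater than $1/2$. The decoder may be adaptive and non-linear. Indeed, suppose Definition \ref{def:ldc} fails for $(k,Z)$. Draw the sources uniformly and overwrite the positions in $Z$ by zero. Given the coins of the decoder and the symbols it has read, $W_k$ is still uniform, so the decoder succeeds with probability $1/|\F| \leq 1/2$.

As in \cite{KT, GKST}, we may choose decoding sets greedily, taking $Z$ to be the union of the earlier ones. This gives $n_0 = \lceil \delta N/q \rceil$ disjoint nonempty decoding sets for each color $k$. Write each as a {\em decoding tuple} $(a_0, \cdots, a_{q-1})$ with
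\begin{eqnarray}
\be_k = \lambda_0 \bv_{a_0} + \cdots + \lambda_{q-1} \bv_{a_{q-1}}, \qquad \lambda_0 \neq 0, \label{eq:tuple}
\end{eqnarray}
where a smaller set is padded by repeating an entry with coefficient zero. By disjointness,
\begin{eqnarray}
\mbox{a decoding tuple is determined by its color and any one of its entries.} \label{eq:det}
\end{eqnarray}
To {\em discard} a source is to delete its coordinate from all vectors. Equation (\ref{eq:tuple}) remains true for the colors that are kept, and its left side becomes zero for the others.

\subsection{Graph Definitions}

\begin{definition}[Relation System]
A relation system of order $s$ and width $c$ consists of the following.
\begin{enumerate}
\item Disjoint vertex sets $B_1, \cdots, B_t$, called parts, of sizes $N_i \geq 2s$, and a partition of $[t]$ into two nonempty sides $I_1, I_2$.
\item Positive integers $c_i$ with $\sum_i c_i \leq c$. Each vertex of $B_i$ holds at most $c_i$ of the vectors $\bv_n$.
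\item A nonempty finite set $\R$ of relations. A relation $g$ has a color $k(g)$ and, for each $i$, a vertex $b_i(g) \in B_i$ and a vector $\bw_i(g)$ in the span of the vectors held by $b_i(g)$, such that
\begin{eqnarray}
\sum_{i \in I_1} \bw_i(g) - \sum_{i \in I_2} \bw_i(g) = \be_{k(g)}. \label{eq:rel}
\end{eqnarray}
\end{enumerate}
We set $p_i = s/N_i$ and $p_\sigma = \prod_{i \in \sigma} p_i$. For $b \in B_i$, let $\Omega_b = \{\bw_i(g) : b_i(g) = b\}$, or $\Omega_b = \{{\bf 0}\}$ if $b$ lies in no relation.
\end{definition}

For example, the decoding tuples of a $4$-query code form a system of width $4$. The parts are four copies of $[N]$, two on each side, and the vectors $\bw_i(g)$ are the terms of (\ref{eq:tuple}) up to sign.

\begin{definition}[$\Lambda$-Spread System]
A system is $\Lambda$-spread if, for every $\sigma$ contained in one side (including $\sigma = \emptyset$), at most $|\R| p_\sigma/(\Lambda s)$ relations have a given color and given vertices in the parts $i \in \sigma$.
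\end{definition}

For example, $\sigma = \emptyset$ requires that each color has at most a fraction $1/(\Lambda s)$ of the relations. Since $\R$ is nonempty, a $\Lambda$-spread system satisfies
\begin{eqnarray}
|\R| \, p_\sigma \geq \Lambda s \quad \mbox{for every $\sigma$ contained in one side.} \label{eq:many}
\end{eqnarray}

\begin{definition}[Storage Graph]
A node of side $I$ is a set $T$ with $s$ vertices from each part $i \in I$ and $s-1$ vertices from each other part. A relation $g$ is an edge at $T$ if $T$ contains $b_i(g)$ exactly for $i \in I$. The other end $T'$ of the edge is obtained by replacing these vertices with the $b_i(g)$, $i \notin I$. The space of $T$ is
\begin{eqnarray*}
\mathcal{Z}_T = \Big\{ \sum_{b \in T} \bz_b : \bz_b \in \Omega_b \Big\} \subset \F^K.
\end{eqnarray*}
\end{definition}

If each node stores the coded symbols held by its vertices, then each edge $g$ decodes $W_{k(g)}$, so this is a storage code over a graph in the sense of \cite{LS}. For example, let $s=1$ and $W_1 = (V_1 + 2V_2) - (V_3 + V_4)$. The edge joins $\{V_1, V_2\}$ to $\{V_3, V_4\}$, and the combinations $V_1 + 2V_2$ and $V_3 + V_4$ agree in the undesired sources $W_2, \cdots, W_K$. In general, (\ref{eq:rel}) gives the following {\em alignment} on an edge $g$ from a node $T$ of side $I$ to $T'$.
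\begin{eqnarray}
\bz = \sum_{b \in T} \bz_b \in \mathcal{Z}_T, \quad \bz_{b_i(g)} = \bw_i(g) ~\forall i \in I \quad \Longrightarrow \quad \bz - \be_{k(g)} \mbox{ or } \bz + \be_{k(g)} \mbox{ lies in } \mathcal{Z}_{T'}. \label{eq:align}
\end{eqnarray}

\section{Results}

We first state the bound on LDCs and then the converse for relation systems from which it follows.

\subsection{Length of Linear LDCs: $N \geq K^{q/(q-2)-o(1)}$}

\begin{theorem}\label{thm:main} [Arbitrary Fields]
Fix an integer $q \geq 3$ and $\delta, \epsilon > 0$. There is $N^* = N^*(q,\delta,\epsilon)$ such that, over every field, every linear $(q,\delta)$-LDC of length $N \geq N^*$ satisfies
\begin{eqnarray*}
K < N^{1 - 2/q + \epsilon}.
\end{eqnarray*}
\end{theorem}

The proof is given in Section \ref{sec:main}. The same bound holds for the dimension of a linear locally correctable code, where every $\bv_n$ has the property required of $\be_k$ in Definition \ref{def:ldc}. To see this, choose a basis among the $\bv_n$ as the unit vectors.

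\subsection{Converse for Relation Systems: Internal Edges and Polynomials}

\begin{theorem}\label{thm:system} [Spread Systems]
For all positive integers $c, \rho$ there is $\Lambda = \Lambda(c,\rho)$ such that the following holds over every field. Let $s \geq \Lambda$ be a power of two and let $d$ be an integer with $\rho s \leq d \leq K/2$. Suppose that for every set $S$ of $d$ colors, the code has a $\Lambda$-spread relation system of order $s$ and width $c$ whose colors all lie in $S$. Then
\begin{eqnarray}
\left( \frac{K}{4d} \right)^{\rho} \leq (2N)^c. \label{eq:system}
\end{eqnarray}
\end{theorem}

The proof is given in Section \ref{sec:system}. It rests on one identity. If $G$ is a multilinear polynomial on $\F^K$ and $\partial_k G$ is its formal derivative in the $k$-th variable, then
\begin{eqnarray}
G(\bz) - G(\bz \mp \be_k) = \pm \, \partial_k G(\bz). \label{eq:diff}
\end{eqnarray}
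Suppose $G$ is already known to vanish at both ends of a $W_k$-edge. The edge is then internal to the zero set of $G$, and (\ref{eq:align}) and (\ref{eq:diff}) force $\partial_k G$ to vanish at the aligned points.

Consider first an ideal two-query code, in which every $\bv_n$ appears for every $k$ in an equation $\lambda \bv_n - \mu \bv_{n'} = \be_k$ with $\lambda \neq 0$. Let $P$ be multilinear and homogeneous of degree $d$, and suppose it vanishes at every $\bv_n$. Every edge is internal, so each $\partial_k P$ vanishes at every $\bv_n$ as well. After $d$ repetitions, all coefficients of $P$ are zero. Thus $N$ linear conditions determine $\binom{K}{d}$ coefficients, and $N \geq \binom{K}{d}$.

With four queries, an edge gives vanishing only on the part of $\mathcal{Z}_T$ where two of the $\bz_b$ are prescribed, and different edges prescribe different values. We show that a polynomial of degree $\rho s$ vanishes on all of $\mathcal{Z}_T$ once $T$ has sufficiently many well-placed edges, a large constant times $s$. With $d$ colors, a typical node has about $dN(s/N)^2$ edges, which is enough when $ds \gg N$. Taking $s$ and $d$ slightly below $K$ gives the exponent $2$.

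\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}: Arbitrary Fields}\label{sec:main}

We use Theorem \ref{thm:system}. In this section the constants in $\Omega(\cdot)$ depend only on $q, \delta, \epsilon$, and $N$ is large in terms of these. Suppose $K \geq N^{1-2/q+\epsilon}$. Let $s$ be the power of two in $[N^{1-2/q}, 2N^{1-2/q})$, and set
\begin{eqnarray*}
p = s/N, \qquad x = \lceil N^{\epsilon/5} \rceil, \qquad d = x^3 s.
\end{eqnarray*}
After discarding sources we may assume $K = x^4 s$. As $p \geq N^{-2/q}$, we have
\begin{eqnarray}
N p^{\lfloor q/2 \rfloor} \geq 1, \qquad K N p^{q-1} = x^4 N^2 p^q \geq x^4. \label{eq:par}
\end{eqnarray}

We will find a set $\mathcal{K}$ of $\Omega(K)$ colors such that, after the other sources are discarded, every $d$-subset $S$ of $\mathcal{K}$ has an $\Omega(x)$-spread system of order $s$ and width $2q$. Theorem \ref{thm:system} with $c = 2q$ and $\rho = \lceil 10q/\epsilon \rceil + 1$ then gives $(\Omega(x))^\rho \leq (2N)^{2q}$. This is false for large $N$, because $x^\rho \geq N^{2q + \epsilon/5}$.

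\subsubsection{Even $q$}

Let $\mathcal{K} = [K]$. The parts are $q$ copies of $[N]$, with $q/2$ on each side, and the relations are the decoding tuples with colors in $S$. Then $|\R|/s = \Omega(x^3 N)$. Each color has at most $N$ relations, which settles $\sigma = \emptyset$. For $\sigma \neq \emptyset$, at most one relation has a given color and given vertices by (\ref{eq:det}), while $|\R| p_\sigma / s = \Omega(x^3)$ by (\ref{eq:par}). So the system is $\Omega(x^3)$-spread.

\subsubsection{Odd $q$ with many heavy tuples}

Let $q = 2j+1$, and call the sets of positions $\{1, \cdots, j\}$ and $\{j+1, \cdots, 2j\}$ the two halves. For a nonempty subset $\tau$ of a half, a decoding tuple is {\em $\tau$-heavy} if more than $x^2 p^{|\tau| - j}$ decoding tuples agree with it in the positions $\{0\} \cup \tau$.

Suppose that for some $\tau$, at least $2^{-j-2} K n_0$ tuples are $\tau$-heavy. Each color has at most $N$ tuples, so there is a set $\mathcal{K}$ of $\Omega(K)$ colors with $\Omega(N)$ such tuples each. The $\tau$-heavy tuples show at most
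\begin{eqnarray*}
N' = \lceil K N p^{j - |\tau|}/x^2 \rceil
\end{eqnarray*}
patterns in the positions $\{0\} \cup \tau$, and $N' \geq 2s$ by (\ref{eq:par}).

Form one part of size $N'$ from these patterns, padded with unused vertices. A pattern holds the vectors of its $|\tau|+1$ entries. The side $I_1$ consists of this part and one copy of $[N]$ for each of the other $j - |\tau|$ positions in the half containing $\tau$. The side $I_2$ consists of $j$ copies of $[N]$ for the other half. The relations are the $\tau$-heavy tuples with colors in $S$, where the terms of (\ref{eq:tuple}) in the positions $\{0\} \cup \tau$ are added to form one vector.

Again $|\R|/s = \Omega(x^3 N)$, which settles $\sigma = \emptyset$. Moreover,
\begin{eqnarray*}
p_{I_1} = \frac{s}{N'} \, p^{j - |\tau|} \geq \frac{1}{2x^2 N}, \qquad p_{I_2} = p^j \geq \frac{1}{N}.
\end{eqnarray*}
Hence $|\R| p_\sigma/s = \Omega(x)$ for every $\sigma$ in a side. By (\ref{eq:det}), the system is $\Omega(x)$-spread.

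\subsubsection{Odd $q$ with few heavy tuples}

There are at most $2^{j+1}$ choices of $\tau$. So in the remaining case, at least $K n_0/2$ tuples are heavy for no $\tau$. Call these tuples {\em plain}. By the Cauchy--Schwarz inequality, the number of ordered pairs $(a, a')$ of distinct plain tuples with $a_0 = a'_0$ is at least $(K n_0/2)^2/N - K n_0 = \Omega(K^2 N)$. The two tuples of such a pair have different colors by (\ref{eq:det}).

A random bipartition of the colors shows that for some $\mathcal{K}_0 \subset [K]$, there are $\Omega(K^2 N)$ pairs in which $a$ has its color in $\mathcal{K}_0$ and $a'$ does not. We keep only these pairs. Each color is the color of $a$ in at most $KN$ pairs, so there is a set $\mathcal{K} \subset \mathcal{K}_0$ of $\Omega(K)$ colors with $\Omega(KN)$ pairs each.

Discard the sources outside $\mathcal{K}$. For a pair in which $a$ has color $k \in \mathcal{K}$, eliminating $\bv_{a_0}$ gives
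\begin{eqnarray*}
\be_k = \sum_{i=1}^{2j} \lambda_i \bv_{a_i} - \frac{\lambda_0}{\lambda'_0} \sum_{i=1}^{2j} \lambda'_i \bv_{a'_i}.
\end{eqnarray*}
The relations are these equations with $k \in S$. The parts are $4j$ copies of $[N]$. One side consists of the first halves of $a$ and $a'$, and the other consists of the second halves. We have
\begin{eqnarray}
|\R| p_\sigma / s = \Omega(x^3 K N p^{|\sigma|}). \label{eq:glue}
\end{eqnarray}

Fix a color and the entries in the positions $\sigma = \sigma_1 \cup \sigma_2$ of one side, where $\sigma_1$ belongs to $a$ and $\sigma_2$ to $a'$. We count the relations with these data, using (\ref{eq:det}).
\begin{enumerate}
\item Both sets are empty. There are at most $KN$ relations, and (\ref{eq:glue}) is $\Omega(x^3 KN)$.
\item Exactly one set is empty. If $\sigma_1 \neq \emptyset$, then $a$ is determined and $a'$ has at most $K$ choices. If $\sigma_2 \neq \emptyset$, then $a'$ has at most $K$ choices and each determines $a$. Since $|\sigma| \leq j$, (\ref{eq:glue}) is $\Omega(x^3 K)$ by (\ref{eq:par}).
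\item Neither set is empty. Then $a$ is determined, and so is $a'_0$. As $a'$ is plain, it has at most $x^2 p^{|\sigma_2| - j}$ choices. Since $|\sigma| \leq |\sigma_2| + j$, (\ref{eq:glue}) is $\Omega(x^7 p^{|\sigma_2| - j})$ by (\ref{eq:par}).
\end{enumerate}
So the system is $\Omega(x^3)$-spread. This covers all cases and proves Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:system}: Spread Systems}\label{sec:system}

Let $r = \rho s$. We fix the following constants, which depend only on $c$ and $\rho$.
\begin{eqnarray*}
\kappa = 2^{-c-4}, \quad A = \frac{8c}{\kappa}, \quad D = \frac{4A\rho}{\kappa}, \quad m = \binom{D+c}{c}, \quad \alpha_i = \frac{\kappa}{12 c A (2c)^{i-1}}.
\end{eqnarray*}
Next choose a power of two $J$, an integer $\Delta$, and $\gamma > 0$, in this order, so that
\begin{eqnarray}
J \geq \frac{2m}{\alpha_c}, \qquad \Delta \geq \max\Big\{ \frac{4\rho}{\kappa}, \frac{2m J^{c^2}}{\alpha_1} \Big\}, \qquad 2^{c+1} \gamma \Delta + c m \gamma (4\Delta)^{m-1} \leq \frac{\kappa}{2}. \label{eq:const}
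\end{eqnarray}
Finally, let $\Lambda = \max\{ J^c, \; \gamma^{-1} (2^{2c+2}/\gamma)^{c(cm+1)} \}$. Note that a system of width $c$ has at most $c$ parts.

\subsubsection{Cleaning the system}

The {\em rank} of a set of points of $\F^K$ is the dimension of the span of their evaluation functionals on the polynomials of degree at most $D$. Each $\Omega_b$ lies in a subspace of dimension at most $c$, so its rank is between $1$ and $m$. A set of relations through a vertex $b \in B_i$ is {\em deficient} if its vectors $\bw_i(g)$ have smaller rank than $\Omega_b$. Let $\mu_b$ be the largest size of a deficient set at $b$.

A relation is {\em light} if, for every $\sigma$ in a side with $|\sigma| \geq 2$, at most $\gamma |\R| p_\sigma/s$ relations share its vertices in the parts $i \in \sigma$.

\begin{lemma}[Clean System]\label{lem:clean}
From a $\Lambda$-spread system we can obtain a $\gamma^{-1}$-spread system with the same order and width and no new colors, in which
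\begin{enumerate}
\item[(a)] each vertex of $B_i$ lies in at most $4|\R|/N_i$ relations,
\item[(b)] $\sum_{b \in B_i} \mu_b \leq \gamma |\R|$ for each $i$,
\item[(c)] at least half of the relations are light.
\end{enumerate}
\end{lemma}

{\it Proof:} We proceed in rounds. Each round starts by splitting every vertex of every $B_i$ into copies that lie in at most $\lceil |\R|/N_i \rceil$ relations each. This gives at most $2N_i$ vertices, and we add unused vertices to reach exactly $2N_i$. As $|\R| \geq N_i$ by (\ref{eq:many}), property (a) now holds. The spread parameter falls by a factor of at most $2^c$. If (b) and (c) hold, we stop. Otherwise we perform one of two steps.

If (b) fails for $B_i$, keep only a largest deficient set at each $b \in B_i$. More than $\gamma|\R|$ relations remain, so the spread parameter falls by a factor of at most $1/\gamma$. The maximum rank of $\Omega_b$, over the vertices $b \in B_i$ that lie in a relation, strictly decreases.

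If (c) fails, then for some $\sigma$ at least $2^{-c-1}|\R|$ relations violate the lightness condition. Keep only these. They show fewer than $s/(\gamma p_\sigma)$ tuples of vertices in the parts $i \in \sigma$. Merge these parts into one part of size $\lceil s/(\gamma p_\sigma) \rceil \geq 2s$, consisting of these tuples and unused vertices. A tuple holds all the vectors of its entries, and a relation $g$ has the vector $\sum_{i \in \sigma} \bw_i(g)$ in the new part. The new part has $p_i \geq \gamma p_\sigma/2$, so the spread parameter falls by a factor of at most $2^{c+2}/\gamma$.

Splitting vertices and deleting relations do not increase the maximum rank in any part. So the first step occurs at most $cm$ times between two merges, and there are at most $c-2$ merges. Thus there are at most $c(cm+1)$ rounds, each losing a factor of at most $2^{2c+2}/\gamma$. By the choice of $\Lambda$, the system is $\gamma^{-1}$-spread throughout.

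\hfill\QED

\subsubsection{A subgraph with enough edges at every node}

Consider a clean system, and keep only the light relations as edges of its storage graph. The sets $\Omega_b$ are not changed. When we consider edges at a node of side $I$, the {\em vertices} of a relation $g$ will mean only the $b_i(g)$ with $i \in I$. A set $H$ of edges at a node is {\em generic} if
\begin{enumerate}
\item[(G1)] $|H| \geq \kappa \Delta s$ and its relations have distinct colors,
\item[(G2)] any two of its relations share at most one vertex,
\item[(G3)] each vertex lies in at most $A\Delta$ of its relations,
\item[(G4)] no $m$ of its relations through a common vertex form a deficient set there.
\end{enumerate}

\begin{lemma}[Generic Subgraph]\label{lem:core}
There is a nonempty set $\mathcal{T}$ of nodes such that each $T \in \mathcal{T}$ has a generic set of edges whose other ends lie in $\mathcal{T}$.
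\end{lemma}

{\it Proof:} Fix a side $I$ and let $\theta_I = \Delta s/(p_I |\R|)$. By (\ref{eq:many}) and (\ref{eq:const}), $\theta_I \leq \gamma\Delta \leq 1$. At a node $T$ of side $I$, sample each edge independently with probability $\theta_I$. Among the sampled relations, let
\begin{itemize}
\item $\xi_1$ count the ordered pairs that have the same color or share at least two vertices,
\item $\xi_2$ count the ordered pairs that share exactly one vertex,
\item $\xi_3$ count the ordered $m$-tuples that pass through a common vertex, are deficient there, and are otherwise pairwise disjoint.
\end{itemize}
The members of each pair or tuple are distinct relations. Let $\beta(T)$ be the expectation of $\xi_1 + \xi_2/(A\Delta) + \xi_3$.

Now choose $T$ uniformly among the nodes of side $I$. A light relation is an edge at $T$ with probability between $2^{-c} p_I$ and $p_I$, because $N_i \geq 2s$. By (c),
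\begin{eqnarray}
\mathbb{E}[\theta_I \deg T] \geq 2^{-c-1} \Delta s = 8 \kappa \Delta s. \label{eq:deg}
\end{eqnarray}

Two distinct relations whose vertices agree exactly in the parts $\sigma \subset I$ are both sampled with probability at most
\begin{eqnarray*}
\theta_I p_I \cdot \frac{\theta_I p_I}{p_\sigma} = \frac{\Delta s}{|\R|} \cdot \frac{\Delta s}{|\R| p_\sigma}.
\end{eqnarray*}
Fix the first relation and $\sigma$. At most $\gamma|\R|p_\sigma/s$ choices of the second have the same color, by the spread property. If $|\sigma| \geq 2$, there are at most $\gamma|\R|p_\sigma/s$ choices in total, by lightness. If $|\sigma| = 1$, there are at most $4|\R|p_\sigma/s$ choices, by (a). Summing over the first relation and $\sigma$,
\begin{eqnarray*}
\mathbb{E}[\xi_1] \leq 2^{c+1} \gamma \Delta \cdot \Delta s, \qquad \mathbb{E}[\xi_2] \leq 4c\Delta \cdot \Delta s.
\end{eqnarray*}

A deficient $m$-tuple at $b \in B_i$ has rank less than $m$, so some entry does not raise the rank of its predecessors. The relations at $b$ that do not raise the rank of a given deficient set form a deficient set, so this entry has at most $\mu_b$ choices. Hence there are at most $m \mu_b (4|\R|/N_i)^{m-1}$ deficient $m$-tuples at $b$. One that is otherwise disjoint is sampled with probability at most
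\begin{eqnarray*}
\theta_I p_I \Big( \frac{\theta_I p_I}{p_i} \Big)^{m-1} = \frac{\Delta s}{|\R|} \Big( \frac{\Delta N_i}{|\R|} \Big)^{m-1}.
\end{eqnarray*}
By (b), $\mathbb{E}[\xi_3] \leq c m \gamma (4\Delta)^{m-1} \cdot \Delta s$. Combining the three bounds with (\ref{eq:const}) and $4c/A = \kappa/2$, we get
\begin{eqnarray}
\mathbb{E}[\beta(T)] \leq \kappa \Delta s. \label{eq:beta}
\end{eqnarray}

Repeatedly delete any node $T$, of either side $I$, whose current degree is less than $(\kappa\Delta s + \beta(T))/\theta_I$. The graph is bipartite, so by (\ref{eq:deg}) and (\ref{eq:beta}) these thresholds, summed over the nodes of one side, are at most a quarter of the number of edges. Therefore at most half of the edges are deleted, and a nonempty set $\mathcal{T}$ of nodes remains.

For $T \in \mathcal{T}$, the expected number of sampled edges that lead into $\mathcal{T}$ is at least $\kappa\Delta s + \beta(T)$. Fix a sample in which this number is at least $\kappa\Delta s + \xi_1 + \xi_2/(A\Delta) + \xi_3$, and keep the sampled edges that lead into $\mathcal{T}$. Remove one relation from each pair counted by $\xi_1$ and from each tuple counted by $\xi_3$. This ensures distinct colors, (G2) and (G4). A vertex that still lies in $y > A\Delta$ relations accounts for $y(y-1) \geq y A\Delta$ of the pairs counted by $\xi_2$. So removing all relations through such vertices costs at most $\xi_2/(A\Delta)$. The remaining set is generic.

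\hfill\QED

\subsubsection{From the edges of a node to its whole space}

The next lemma prevents the drift. It says that a polynomial of degree at most $r$ which vanishes at the aligned points of a generic set of edges vanishes on $\mathcal{Z}_T$, even if $r$ colors are unavailable.

\begin{lemma}[Aligned Points]\label{lem:point}
Let $H$ be a generic set of edges at a node $T$ of side $I$, and let $S_0$ be a set of at most $r$ colors. Let $Q$ be a polynomial of degree at most $r$ that does not vanish on all of $\mathcal{Z}_T$. Then there are $g \in H$ with $k(g) \notin S_0$ and $\bz_b \in \Omega_b$, $b \in T$, such that
\begin{eqnarray*}
\bz_{b_i(g)} = \bw_i(g) ~~\forall i \in I, \qquad Q\Big( \sum_{b \in T} \bz_b \Big) \neq 0.
\end{eqnarray*}
\end{lemma}

{\it Proof:} Number the parts so that $I = \{1, \cdots, j\}$, and list the vertices of $T$ part by part in this order, with the parts outside $I$ last. We will assign the values $\bz_b$ one at a time along this list.

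{\bf Allowed values:} For each $b$, choose an ordered basis $f_{b,1}, f_{b,2}, \cdots$ of the functions on the finite set $\Omega_b$, such that for every $e$ an initial segment spans the restrictions of the polynomials of degree at most $e$. The degree of a basis function is the least such $e$ whose segment contains it. The function $Q(\sum_b \bz_b)$ on $\prod_b \Omega_b$ is nonzero. It has a unique expansion in the products $\prod_b f_{b,\ell_b}(\bz_b)$, and each product that occurs has total degree at most $r$.

Take the occurring product that is lexicographically largest, comparing the index of the last vertex first. Denote its indices by $\ell_b^*$, and let $d_b$ be the degree of $f_{b,\ell_b^*}$. Then $\sum_b d_b \leq r$.

We maintain the following invariant. After the assigned values are substituted, the coefficient of $\prod f_{b,\ell_b^*}$, where the product is over the unassigned vertices, is nonzero. This holds at the start, and at the end it says that $Q(\sum_b \bz_b) \neq 0$. Suppose $b$ is the next vertex. By lexicographic maximality, the coefficient to be kept nonzero is a combination of the $f_{b,\ell}(\bz_b)$ with $\ell \leq \ell_b^*$. By the invariant, $f_{b,\ell_b^*}$ occurs in it. So it is a polynomial in $\bz_b$ of degree at most $d_b$ that does not vanish on all of $\Omega_b$. Call a value {\em allowed} if it is not a zero of this polynomial.

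An allowed value always exists. If $d_b \leq D$, the relations through $b$ whose values are not allowed form a deficient set. By (G4),
\begin{eqnarray}
\mbox{if $d_b \leq D$, fewer than $m$ relations of $H$ through $b$ have a value that is not allowed.} \label{eq:allow}
\end{eqnarray}

Remove from $H$ the relations with colors in $S_0$ and the relations through a vertex with $d_b > D$. By (G1) and (G3), this removes at most $r + (r/D)A\Delta \leq \kappa\Delta s/2$ relations. Denote the rest by $H_0$, so that $|H_0| \geq \kappa\Delta s/2$.

{\bf Unbalanced parts:} For $i \leq j$, let $n_i = s/J^{i-1}$, which is an integer. Set
\begin{eqnarray*}
\phi = \prod_{i \leq j} \frac{n_i}{s} \geq J^{-c^2}, \qquad M_1 = 3cA\Delta\phi s, \qquad M_{i+1} = n_i.
\end{eqnarray*}
Choose independent uniform subsets $U_i \subset T \cap B_i$ of sizes $n_i$. A relation of $H_0$ {\em survives} if all its vertices lie in these subsets, which happens with probability $\phi$.

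Given that $g$ survives, the expected number of other surviving relations through $b_i(g)$ is at most $A\Delta\phi s/n_i$, by (G2) and (G3). By Markov's inequality, with conditional probability at least $1/2$ this number is at most $2cA\Delta\phi s/n_i$ for every $i$. Let $H_1$ be the set of surviving relations with this property, and fix subsets for which $|H_1| \geq \phi|H_0|/2 \geq \alpha_1 M_1$. Since $\Delta\phi \geq 1$, the following statement holds for $i = 1$.
\begin{quote}
$(\ast_i)$ $H_i \subset H_1$ has at least $\alpha_i M_i$ relations. For $i \leq i' \leq j$, each vertex of part $i'$ lies in at most $M_i/n_{i'}$ of them. Each $g \in H_i$ satisfies $\bz_{b_{i'}(g)} = \bw_{i'}(g)$ for all $i' < i$.
\end{quote}
By (\ref{eq:const}), we also have
\begin{eqnarray}
\alpha_i M_i \geq 2 m n_i, \qquad 1 \leq i \leq j. \label{eq:room}
\end{eqnarray}

{\bf Assignment:} Assume $(\ast_i)$ with $i \leq j$, and go through the vertices $b$ of part $i$ in order. We will pick at most one relation of $H_i$ at each. A vertex of a part $i'$ with $i < i' \leq j$ is {\em full} once it lies in $n_i/n_{i'}$ picked relations. If some $g \in H_i$ through $b$ has an allowed value at $b$ and no full vertex, pick it and set $\bz_b = \bw_i(g)$. Otherwise assign any allowed value. Let $H_{i+1}$ be the set of picked relations and let $h = |H_{i+1}|$.

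Every relation of $H_i$ falls in one of three classes.
\begin{enumerate}
\item A pick was made at its vertex in part $i$. There are at most $h M_i/n_i$ such relations.
\item It contains a vertex that is full at the end. Part $i'$ has at most $h n_{i'}/n_i$ full vertices, which lie in at most $h M_i/n_i$ relations in total.
\item Its value in part $i$ was not allowed. By (\ref{eq:allow}), there are at most $m|U_i| = m n_i$ such relations.
\end{enumerate}
Therefore
\begin{eqnarray*}
\alpha_i M_i \leq \frac{c h M_i}{n_i} + m n_i \overset{(\ref{eq:room})}{\leq} \frac{c h M_i}{n_i} + \frac{\alpha_i M_i}{2},
\end{eqnarray*}
so $h \geq \alpha_i n_i/(2c) = \alpha_{i+1} M_{i+1}$. The other two claims in $(\ast_{i+1})$ hold by construction.

In the end $H_{j+1}$ is nonempty. Take any $g \in H_{j+1}$ and assign allowed values to the remaining vertices of $T$.

\hfill\QED

\subsubsection{Propagation through internal edges}

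Let $P = \sum_{|S| = d} a_S \prod_{k \in S} y_k$ be a homogeneous multilinear polynomial of degree $d$ on $\F^K$. For a set $S'$ of colors, write $\partial_{S'}$ for the product of the derivatives $\partial_k$, $k \in S'$. Impose the polynomial identities
\begin{eqnarray}
\partial_{S'} P\Big( \sum_{i=1}^{cs} u_i \bv_{a_i} \Big) \equiv 0, \qquad \forall \, |S'| = d - r, ~~ \forall (a_1, \cdots, a_{cs}) \in [N]^{cs}, \label{eq:cond}
\end{eqnarray}
in the variables $u_1, \cdots, u_{cs}$.

\begin{lemma}[Internal Edges]\label{lem:internal}
If $P$ satisfies (\ref{eq:cond}), then $P = 0$.
\end{lemma}

{\it Proof:} Fix a set $S$ of $d$ colors. Clean its system by Lemma \ref{lem:clean}, and take $\mathcal{T}$ from Lemma \ref{lem:core}. We claim that
\begin{eqnarray}
\partial_{S'} P \mbox{ vanishes on } \mathcal{Z}_T \quad \mbox{for all } T \in \mathcal{T} \mbox{ and all } S' \subset S \mbox{ with } |S'| \geq d - r. \label{eq:claim}
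\end{eqnarray}
We use induction on $|S'|$. A node holds at most $cs$ code vectors, so the case $|S'| = d-r$ follows from (\ref{eq:cond}).

Let $|S'| > d - r$, and suppose that $Q = \partial_{S'} P$ does not vanish on $\mathcal{Z}_T$ for some $T \in \mathcal{T}$. The degree of $Q$ is at most $r$. Apply Lemma \ref{lem:point} with $S_0 = S \setminus S'$. It gives an edge of some color $k \in S'$ from $T$ to a node $T' \in \mathcal{T}$, and a point $\bz \in \mathcal{Z}_T$ with $Q(\bz) \neq 0$ to which (\ref{eq:align}) applies. So $\bz' = \bz \mp \be_k$ lies in $\mathcal{Z}_{T'}$ for one of the two signs.

By induction, $G = \partial_{S' \setminus \{k\}} P$ vanishes on both $\mathcal{Z}_T$ and $\mathcal{Z}_{T'}$, so the edge is internal. Then
\begin{eqnarray*}
\pm Q(\bz) = \pm \partial_k G(\bz) \overset{(\ref{eq:diff})}{=} G(\bz) - G(\bz') = 0,
\end{eqnarray*}
a contradiction. This proves (\ref{eq:claim}).

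For $S' = S$, the derivative is the constant $a_S$. As $\mathcal{T}$ and $\mathcal{Z}_T$ are nonempty, $a_S = 0$. Since $S$ was arbitrary, $P = 0$.

\hfill\QED

It remains to count. Each identity in (\ref{eq:cond}) concerns a form of degree $r$ in $cs$ variables, so it amounts to at most $2^{r+cs}$ linear equations in the $\binom{K}{d}$ coefficients of $P$. By Lemma \ref{lem:internal}, these equations have only the zero solution. Hence
\begin{eqnarray*}
N^{cs} \, 2^{r + cs} \geq \frac{\binom{K}{d}}{\binom{K}{d-r}} \geq \Big( \frac{K-d}{d} \Big)^r \geq \Big( \frac{K}{2d} \Big)^r.
\end{eqnarray*}
Taking $s$-th roots and recalling $r = \rho s$ gives (\ref{eq:system}). This proves Theorem \ref{thm:system}.

\section{Discussion}

The exponent $q/(q-2)$, previously available for small alphabets, holds for linear codes over every field. Over $\F_2$, a node of the Kikuchi graph can be represented by the sum of its symbols, and all its edges align with this one combination. Over a large field the edges align with different combinations, and Lemma \ref{lem:point} shows that a polynomial of low degree still ties them together. This is what lets our internal edge argument, which resembles that of \cite{LS}, continue for many steps.

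Several questions remain. We lose a factor $N^{\epsilon}$ where the binary proofs lose a power of $\log N$. The loss comes from keeping $\rho$ constant, since $\Lambda$ grows quickly with $\rho$. The proof also uses that each symbol is a single field element and that the encoding is linear, so it does not cover vector linear codes with long symbols or non-linear codes over large alphabets. Finally, we do not determine the optimal length of LDCs, and we do not improve the exponent for binary codes.

\end{document}
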